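\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\kg}{\mathfrak{k}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Bc}{\mathcal{B}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
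\newtheorem{quest}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Generalized Ricci flows and interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\K$ be a compact simple Lie group. We show that every translation surface with horizontal slits and at least one end determines a smooth Riemannian metric and a closed $3$-form on a power $\K^n$, and that the generalized Ricci flow of this pair consists in lengthening the slits at constant speed. This proves, for compact Riemannian targets and in every genus, a conjecture of Costello. We then determine the long-time behaviour of all these solutions, with no homogeneity assumption. The singular time is the length of the shortest horizontal saddle connection. If there is none, the flow converges to a Bismut-flat metric which can be read off from the horizontal foliation. As an application, arbitrarily small perturbations of a generic Bismut-flat metric on $\K^n$, $n\geq2$, flow to a different Bismut-flat metric, given by a first return map of an interval exchange.
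\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A pair $(g,H)$, consisting of a Riemannian metric and a closed $3$-form, evolves by the \emph{generalized Ricci flow} \cite{GFS21} if
\begin{equation}\label{eq:GRF}
\frac{\partial}{\partial t}g=-2\Ric(g)+\frac12H^2,\qquad \frac{\partial}{\partial t}H=-\dd\dd_g^*H .
\end{equation}
The class $[H]$ is preserved, and when it is non-zero it can prevent a positively curved manifold from shrinking. The basic fixed points are the Bismut-flat pairs on compact Lie groups. Let $\K$ be a compact, simply connected, simple Lie group, with Killing metric $g_0$ and Cartan $3$-form $H_0$. For $k\in\R^n_{>0}$ we denote by
\[
\Bc(k):=\sum_{e=1}^n\frac{k_e}{\pi}\,\rho_e^*(g_0,H_0)
\]
the corresponding standard Bismut-flat pair on $\K^n$, where $\rho_e\colon\K^n\to\K$ are the projections.

Left-invariant solutions in these classes are now well understood. Fusi, Lafuente and Stanfield \cite{FLS26} proved that standard Bismut-flat pairs are stable under left-invariant perturbations. They also found a second, unstable, left-invariant Bismut-flat pair in the class of the Killing pair on $\K\times\K$, and conjectured that a flow line joins the two. Chen, Yu, Chen and Ni \cite{CYCN26} then showed that every left-invariant solution in a Cartan class converges. For inhomogeneous data there are convergence results in the presence of a complex structure \cite{GFJS23}, but otherwise little is known.

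One difficulty is that the limit is not determined by the class. The automorphism group of the free group $F_n$ acts on $\K^n$ by diffeomorphisms, and on $H^3(\K^n,\R)=\R^n$ through $\mathsf{GL}_n(\mathbb Z)$. For $n\geq2$, the class of $\Bc(k)$ therefore contains infinitely many non-isometric Bismut-flat pairs. So one has to ask whether a solution exists for all time, and also which of these fixed points it selects. In this paper we answer both questions for an infinite hierarchy of finite-dimensional families of solutions. The answers are given by the dynamics of flat surfaces.

A \emph{slit surface} is a compact, connected Riemann surface $\Sigma$ with boundary, together with a meromorphic $1$-form $\omega$ which is real along $\partial\Sigma$, such that:
\begin{itemize}
\item all zeros and poles of $\omega$ lie on $\partial\Sigma$;
\item the zeros are simple;
\item the set $P$ of poles is non-empty, and each pole has order at most two.
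\end{itemize}
In the local coordinates $w=\int\omega$ this is a flat surface with horizontal boundary. The zeros are the tips of horizontal slits, and the poles are ends modelled on strips or half-planes. From each tip exactly one horizontal trajectory enters the interior, and we call it a \emph{separatrix}. A separatrix ending at another tip is a \emph{saddle connection}.

Let $T(\Sigma)\in(0,\infty]$ be the length of the shortest saddle connection. For $0\le t<T(\Sigma)$, let $\Sigma_t$ be the slit surface obtained by cutting every separatrix open along its initial segment of length $t/2$. Finally, let $M$ be the space of flat $\K$-bundles over $\Sigma$ trivialized over $P$. It is the same for all $\Sigma_t$, and
\[
M\cong\K^n,\qquad n:=|P|-\chi(\Sigma).
\]
We always assume $n\geq1$.

\begin{maintheorem}\label{main_flow}
Every slit surface $\Sigma$ determines a smooth Riemannian metric $g_\Sigma$ and a closed $3$-form $H_\Sigma$ on the compact manifold $M\cong\K^n$, given by \eqref{eq:gH}. Up to pull-back by diffeomorphisms, the family $(g_{\Sigma_t},H_{\Sigma_t})$, $0\le t<T(\Sigma)$, solves the generalized Ricci flow.
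\end{maintheorem}

The pair $(g_\Sigma,H_\Sigma)$ is a real form of the one introduced by Costello and Yamazaki \cite{CY19} on moduli spaces of bundles over a complex curve, here the double of $\Sigma$. In general their metric is complex and has poles. The conditions defining a slit surface make it positive definite and smooth everywhere.

Costello conjectured that the generalized Ricci flow of these pairs fixes the absolute periods of $\omega$ and moves its relative periods linearly. The conjecture is recorded by Derryberry \cite{Der21}, who checked it in an example of genus zero. In the physics literature it has been derived in genus zero \cite{DLSS21,HLV23} and for elliptic models \cite{LW24,LLW25}. Theorem \ref{main_flow} establishes it for slit surfaces of arbitrary genus. We do not know of an earlier proof when the double has genus at least two.

The group $\K^P$ acts on $M$ by changing the trivializations, and it preserves the pair. This action is transitive only if $\Sigma$ is a disc. Even so, the long-time behaviour can be determined in every case.

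\begin{maintheorem}\label{main_long}
The maximal existence time of the generalized Ricci flow starting at $(g_\Sigma,H_\Sigma)$ is $T=T(\Sigma)$. Moreover:
\begin{enumerate}
\item If $T<\infty$, then $\liminf_{t\to T}\,(T-t)\max_M\big(|R^+|+|H|^2\big)>0$, where $R^+$ is the Bismut curvature.
\item If $T=\infty$, then the separatrices cut $\Sigma$ into half-planes and exactly $n$ infinite horizontal strips, of widths $k_1,\dots,k_n$. Up to diffeomorphisms, the flow converges in the $C^\infty$ topology to $\Bc(k_1,\dots,k_n)$.
\end{enumerate}
\end{maintheorem}

Our main application concerns solutions starting near a Bismut-flat pair. An \emph{interval exchange} $f$ cuts $[0,\ell)$ into consecutive intervals $I_1,\dots,I_n$ and rearranges them by translations. A \emph{connection} is a forward orbit segment, possibly a single point, leading from an interior endpoint of the partition $\{f(I_e)\}$ to an interior endpoint of $\{I_e\}$. By Keane \cite{Kea75}, there is none if the permutation is irreducible and the lengths are rationally independent. When there is none, $I_n$ splits into $n$ subintervals on each of which the itinerary up to the first return to $I_n$ is constant.

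\begin{maintheorem}\label{main_IET}
Let $f$ be an exchange of $n\geq2$ intervals of lengths $k=(k_1,\dots,k_n)$, without connections. Let $k'=(k_1',\dots,k_n')$ be the lengths of the subintervals of its first return map to $I_n$. Then every $C^\infty$ neighbourhood of $\Bc(k)$ contains a pair with the same torsion class whose generalized Ricci flow is immortal and converges, up to diffeomorphisms, to $\Bc(k')$.
\end{maintheorem}

Notice that $k_1'+\dots+k_n'=k_n$, and that any factor may be placed last. Hence, for rationally independent $k$, there are arbitrarily small perturbations of $\Bc(k)$ whose limit has \emph{all} of its factors smaller than the \emph{smallest} initial one. No singularity occurs on the way. On $S^3\times S^3$, with $k_1/k_2$ irrational, the flow performs a division with remainder:
\[
\Bc(k_1,k_2)\ \rightsquigarrow\ \Bc(r,k_2-r),\qquad r=k_1\bmod k_2 .
\]
For $n\geq3$, the return words become arbitrarily long as $k_n\to0$, and the surfaces involved have doubles of genus $n-1\geq2$. By \cite{FLS26}, none of this can happen for small left-invariant perturbations.

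A disc with three poles gives the flow line conjectured in \cite[\S7]{FLS26}. In physics, a renormalization group flow with the same endpoints was found by Georgiou and Sfetsos \cite{GS17}.

\begin{maincorollary}\label{main_het}
For $0<k_1<k_2$ there is an eternal homogeneous generalized Ricci flow on $\K\times\K$ whose limits as $t\to-\infty$ and $t\to+\infty$ are isometric to $\Bc(k_1,k_2)$ and $\Bc(k_1,k_2-k_1)$. For $(k_1,k_2)=(\pi,2\pi)$ it joins the unstable Bismut-flat pair of \cite{FLS26} to the Killing pair.
\end{maincorollary}

To prove Theorem \ref{main_flow}, we identify tangent vectors of $M$ with meromorphic sections over $\Sigma$. The Bismut connections and their curvatures then become residues. The key step is a formula for the Ricci tensor (Theorem \ref{thm:ricci}): up to a gauge term, it is a sum of first Taylor coefficients at the tips. The same coefficients appear when the tips are moved. Theorem \ref{main_long} follows from estimates for harmonic functions on degenerating flat surfaces.

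Our results concern these families, not arbitrary initial data. On a torus with one slit in an irrational direction, the flow would run the Euclidean algorithm forever. That surface has no poles, however, and its moduli space of flat bundles is singular. We leave the following open.

\begin{quest}
Is there an immortal generalized Ricci flow on $S^3\times S^3$ whose rescalings approach infinitely many Bismut-flat pairs, of diameter tending to zero?
\end{quest}

Section \ref{sec:prelim} fixes the setting. In Section \ref{sec:ricci} we construct the pair and compute its curvature. Theorems \ref{main_flow} and \ref{main_long} are proved in Sections \ref{sec:flow} and \ref{sec:long}, and Theorem \ref{main_IET} and Corollary \ref{main_het} in Section \ref{sec:IET}.

\medskip
\noindent\textbf{Conventions and notation.} On $\kg=\operatorname{Lie}(\K)$ we use $\la a,b\ra=-\tr(\ad_a\ad_b)$, extended complex bilinearly to $\kg^\C$. Thus $g_0=\la\cdot,\cdot\ra$ and $H_0=\la[\cdot,\cdot],\cdot\ra$. We set $H^2_{ij}=H_{ikl}H_j{}^{kl}$ and $(\dd^*H)_{jk}=-\nabla^iH_{ijk}$. Flat coordinates are written $w=x+iy$.

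\section{Preliminaries}\label{sec:prelim}

\subsection{Generalized Riemannian geometry}
Let $g$ be a metric and $H$ a $3$-form, not yet assumed closed. Define $\tau$ by $g(\tau(X,Y),W)=H(X,Y,W)$. The \emph{Bismut connections} $\nabla^\pm=\nabla\pm\frac12\tau$ are the metric connections with torsion $\pm\tau$. We write $R^\pm(X,Y,U,W)=g(R^\pm(X,Y)U,W)$ and $\Ric^+(Y,U)=\tr(X\mapsto R^+(X,Y)U)$. Expanding in terms of $\nabla$ gives the standard identities \cite{Bis89,GFS21}
\begin{align}
R^+(X,Y,U,W)-R^-(U,W,X,Y)&=\tfrac12\,\dd H(X,Y,U,W),\label{eq:pair}\\
\Ric^+&=\Ric-\tfrac14H^2-\tfrac12\dd^*H.\label{eq:ricplus}
\end{align}
Since $\nabla^+_YX+[X,Y]=\nabla^-_XY$, tracing the definition of $R^+$ gives (compare \cite{SV20})
\begin{equation}\label{eq:ricdiv}
\Ric^+(Y,U)=\dv(\nabla^+_YU)-Y(\dv U)-\tr\big(X\mapsto\nabla^+_{\nabla^-_XY}U\big).
\end{equation}

\begin{lem}\label{lem:gauge}
Let $(g_t,H_t)$ be a family of pairs on a closed manifold, and let $\vartheta_t$ be a family of $1$-forms. Set $\beta(Y,U)=\Ric^+(Y,U)+(\nabla_Y^+\vartheta)(U)$ and $b(Y,U)=\beta(Y,U)-\beta(U,Y)$. If
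\[
\dot g(X,X)=-2\beta(X,X),\qquad \dot H=\dd b,
\]
then the pull-back of $(g_t,H_t)$ by the flow of $V=\vartheta^\sharp$ solves \eqref{eq:GRF}.
\end{lem}

\begin{proof}
We have $\nabla^+\vartheta=\nabla\vartheta-\frac12\iota_VH$. By \eqref{eq:ricplus}, $\dot g=-2\Ric+\frac12H^2-\mathcal L_Vg$ and $b=-\dd^*H+\dd\vartheta-\iota_VH$. Hence $\dot H=-\dd\dd^*H-\mathcal L_VH$.
\end{proof}

\subsection{Slit surfaces}
Let $C$ be the double of $\Sigma$, to which $\omega$ extends by reflection. Near a tip there is a unique coordinate $\zeta$, taking $\Sigma$ to the upper half-plane, in which $\omega=\pm\zeta\,\dd\zeta$. We call the tip \emph{positive} or \emph{negative} accordingly. The separatrix of a positive tip points to the left, and that of a negative tip points to the right.

A simple pole is \emph{positive} or \emph{negative} according to the sign of its residue. It is a strip end pointing to the left or to the right, respectively. Let $S_\pm$ be the set of tips and simple poles of sign $\pm$, and put $S=S_+\sqcup S_-$. Since $\omega$ has degree $-2\chi(\Sigma)$ on $C$,
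\begin{equation}\label{eq:count}
|S_+|+|S_-|=2n.
\end{equation}
The tips of $\Sigma_t$ are the endpoints of the cuts, and they have the same signs as before. Regluing the cuts is a homotopy equivalence $\Sigma_t\to\Sigma$ fixing $P$. We use it to identify the spaces of flat bundles.

\subsection{Flat connections and residues}\label{sec:res}
Cut $\Sigma$ along $n$ arcs into discs, each containing one pole. The holonomies across these arcs identify $M$ with $\K^n$. Locally on $M$, we represent the points $\rho\in M$ by a smooth family $A=A(\rho)$ of flat connections on the trivial bundle. We take $A$ to vanish near the zeros and poles of $\omega$, and to extend smoothly to $C$ by reflection. Two such families differ by a $\rho$-dependent gauge transformation which is trivial near $P$ and constant near each tip. For $X\in T_\rho M$, the derivative $XA$ is a $\dd_A$-closed $1$-form on $\Sigma$.

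By a \emph{section} we mean a smooth $\kg^\C$-valued function on $\Sigma\setminus S$ which is $\kg$-valued on $\partial\Sigma$, is meromorphic near $S\cup P$, and vanishes at the double poles. It is \emph{holomorphic} if $\bar\partial_A\psi=0$. In that case it extends by reflection to a meromorphic section of a flat unitary bundle $\mathcal E$ over $C$.

A section $\psi$ is \emph{regular} at a tip if it has no pole there. It is \emph{regular} at a simple pole of $\omega$ if it vanishes there. It is \emph{simple} at $s\in S$ if its product with a local coordinate centred at $s$ is regular. We then define $e_s(\psi)\in\kg$ to be the coefficient of $1/\zeta$ if $s$ is a tip, and $|\Res_s\omega|^{1/2}\psi(s)$ if $s$ is a simple pole.

For holomorphic sections $\psi,\psi'$, the form $\la\psi,\psi'\ra\omega$ has poles only on $S$. The residue theorem on $C$ allows us to define
\[
\oint\la\psi,\psi'\ra:=\sum_{s\in S_+}\Res_s\la\psi,\psi'\ra\omega=-\sum_{s\in S_-}\Res_s\la\psi,\psi'\ra\omega .
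\]
For either sign, if $\psi$ and $\psi'$ are simple on $S_\pm$, then
\begin{equation}\label{eq:res}
\oint\la\psi,\psi'\ra=\sum_{s\in S_\pm}\la e_s(\psi),e_s(\psi')\ra .
\end{equation}
In particular, the pairing vanishes if one section is simple and the other is regular on $S_+$, and likewise on $S_-$. We will use this repeatedly.

\section{A formula for the generalized Ricci curvature}\label{sec:ricci}

\subsection{The pair associated to a slit surface}
For $X\in T_\rho M$, consider the following equation for a section $\phi$:
\begin{equation}\label{eq:dbar}
\bar\partial_A\phi=(XA)^{0,1}.
\end{equation}

\begin{lem}\label{lem:solve}
The following hold at every $\rho\in M$.
\begin{enumerate}
\item For each $X$ and each sign, \eqref{eq:dbar} has a unique solution $\phi_X^\pm$ which is simple on $S_\pm$ and regular on $S_\mp$.
\item If \eqref{eq:dbar} has a solution $\phi$ which is regular on all of $S$, then $X=0$ and $\phi=0$.
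\item The map $X\mapsto(e_s(\phi^\pm_X))_{s\in S_\pm}$ is an isomorphism $T_\rho M\to\kg^{S_\pm}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi$ be holomorphic, simple on $S_\pm$ and regular on $S_\mp$. By \eqref{eq:res},
\[
\sum_{s\in S_\pm}|e_s(\psi)|^2=\oint\la\psi,\psi\ra=0 .
\]
So $\psi$ is a holomorphic section of the flat unitary bundle $\mathcal E$ on the closed surface $C$, hence parallel. It vanishes on $P\neq\emptyset$, so $\psi=0$. Complexifying, we get $H^0(C,\mathcal E(S_\pm-P))=0$.

By Riemann--Roch, this bundle has Euler characteristic $(|S_\pm|-n)\dim\K$, so $|S_\pm|\le n$. By \eqref{eq:count}, $|S_\pm|=n$, and $H^1$ vanishes as well. We can therefore solve the reflected equation \eqref{eq:dbar} on $C$ uniquely. By uniqueness the solution is real on $\partial\Sigma$. This proves (1).

For (2), the form $\alpha=XA-\dd_A\phi$ is smooth, $\dd_A$-closed and of type $(1,0)$. Hence $\im\alpha=-\dd_A\im\phi$ is coclosed. As $\im\phi$ vanishes on $\partial\Sigma$, integration by parts gives $\im\phi=0$. Now $\alpha$ is real and of type $(1,0)$, so $\alpha=0$. Thus $XA=\dd_A\phi$ is an infinitesimal gauge transformation which is trivial on $P$. It follows that $X=0$, and then $\phi=0$.

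Statement (3) follows from (2) and $|S_\pm|=n$.
\end{proof}

The sections $\phi^\pm_X$ are obtained by inverting an elliptic operator, so they depend smoothly on all the data. Let $\Hc_\rho$ be the space of holomorphic sections which are simple on $S$. By Lemma \ref{lem:solve}(1), an element of $\Hc_\rho$ is determined by its coefficients $e_s$ on $S_+$, and also by those on $S_-$. By Lemma \ref{lem:solve}(3),
\[
\Phi\colon T_\rho M\to\Hc_\rho,\qquad \Phi_X:=\phi_X^+-\phi_X^-,
\]
is an isomorphism. We define
\begin{equation}\label{eq:gH}
g_\Sigma(X,Y):=\oint\la\Phi_X,\Phi_Y\ra,\qquad H_\Sigma(X,Y,W):=-\oint\la[\Phi_X,\Phi_Y],\Phi_W\ra .
\end{equation}
By \eqref{eq:res}, $g=g_\Sigma$ is positive definite.

A change of the family $A$ by a gauge transformation $h$ replaces $\phi^\pm_X$ by $\Ad(h)^{-1}\phi_X^\pm+h^{-1}Xh$. Hence $g$ and $H=H_\Sigma$ are globally defined on $M$. They are $\K^P$-invariant, because this action is induced by gauge transformations which do not depend on $\rho$.

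\subsection{The Bismut connections}
Equation \eqref{eq:dbar} says that the operators
\[
\Dc_X^\pm:=X+\ad(\phi^\pm_X),
\]
acting on $\rho$-dependent sections, commute with $\bar\partial_A$. Hence their curvatures
\[
F^\pm_{XY}:=X\phi^\pm_Y-Y\phi^\pm_X-\phi^\pm_{[X,Y]}+[\phi^\pm_X,\phi^\pm_Y]
\]
are holomorphic sections. Moreover, $F^\pm_{XY}$ is regular on $S_\mp$. We denote by $\dd^\pm$ the exterior derivative on $M$ coupled to $\Dc^\pm$. Since $\Dc^+-\Dc^-=\ad\Phi$,
\begin{equation}\label{eq:dPhi}
(\dd^\pm\Phi)_{XY}=F^+_{XY}-F^-_{XY}\pm[\Phi_X,\Phi_Y].
\end{equation}

\begin{prop}\label{prop:bismut}
The form $H$ is closed. The Bismut connections of $(g,H)$ are given by
\begin{equation}\label{eq:conn}
e_s(\Phi_{\nabla_X^\pm Y})=X\big(e_s(\Phi_Y)\big)+[\phi^\mp_X(s),e_s(\Phi_Y)],\qquad s\in S_\pm .
\end{equation}
Moreover,
\begin{align}
F^+_{XY}+F^-_{XY}&=[\Phi_X,\Phi_Y]+\Phi_{\tau(X,Y)},\label{eq:structure}\\
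R^+(X,Y,U,W)&=\oint\la F^-_{XY},F^+_{UW}\ra.\label{eq:curv}
\end{align}
\end{prop}

\begin{proof}
Define $\nabla^\pm$ by \eqref{eq:conn}. By \eqref{eq:res}, these connections are metric and satisfy
\[
g(\nabla_X^\pm Y,W)=\oint\la\Dc^\mp_X\Phi_Y,\Phi_W\ra .
\]
Also by \eqref{eq:res}, $\oint\la F^\pm_{XY},\Phi_W\ra=0$. So \eqref{eq:dPhi} shows that the torsion of $\nabla^\pm$ is $\pm\tau$.

By \eqref{eq:dPhi},
\[
F^+_{XY}+F^-_{XY}-[\Phi_X,\Phi_Y]=(\dd^-\Phi)_{XY}+2F^-_{XY}=-(\dd^+\Phi)_{XY}+2F^+_{XY}.
\]
The second expression is simple on $S_+$ and the third is simple on $S_-$. So this section lies in $\Hc_\rho$. Its pairing with $\Phi_W$ is $H(X,Y,W)$, which proves \eqref{eq:structure}.

By \eqref{eq:conn}, $R^\pm(X,Y)$ acts on the coefficient $e_s$, for $s\in S_\pm$, as $\ad F^\mp_{XY}(s)$. Using \eqref{eq:structure} and \eqref{eq:res}, we obtain
\[
R^\pm(X,Y,U,W)=\oint\la F^\mp_{XY},[\Phi_U,\Phi_W]\ra=\oint\la F^\mp_{XY},F^\pm_{UW}\ra .
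\]
This gives \eqref{eq:curv}. It also gives $R^+(X,Y,U,W)=R^-(U,W,X,Y)$, so $\dd H=0$ by \eqref{eq:pair}.
\end{proof}

\subsection{The Ricci tensor}
By \eqref{eq:dbar}, the $\dd_A$-closed form $\dd_A\phi^\pm_X-XA$ has type $(1,0)$. We may thus define holomorphic sections $L_X^\pm$ by
\[
\dd_A\phi_X^\pm-XA=L^\pm_X\,\omega .
\]
Near $S$ we have $L^\pm_X=\partial_w\phi^\pm_X$. Hence $L_X^\pm$ is simple on $S_\mp$ and regular at all simple poles of $\omega$. At a positive tip $z$, $e_z(L^-_X)=\partial_\zeta\phi^-_X(z)$.

\begin{thm}\label{thm:ricci}
There is a $\K^P$-invariant $1$-form $\vartheta$ on $M$, depending smoothly on $\Sigma$, such that
\begin{equation}\label{eq:ricci}
\Ric^+(Y,U)+(\nabla^+_Y\vartheta)(U)=\oint\la L^-_Y,\Phi_U\ra .
\end{equation}
\end{thm}

\begin{proof}
For $s\in S_\pm$ and $a\in\kg$, let $E_{s,a}$ be the local vector field for which $\phi_{s,a}:=\phi^\pm_{E_{s,a}}$ satisfies $e_s(\phi_{s,a})=a$ and is regular on $S\setminus\{s\}$. By \eqref{eq:conn},
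\begin{equation}\label{eq:frame}
\nabla^\pm_XE_{s,a}=E_{s,[\phi^\mp_X(s),a]} .
\end{equation}
At a positive tip $z$ write $\phi_{z,c}=c/\zeta+r_z(c)+O(\zeta)$, where $r_z$ is an $\operatorname{End}(\kg)$-valued function on $M$. Define $\vartheta=\vartheta_1+\vartheta_2$ on the frame associated to $S_+$ by
\[
\vartheta_1(E_{z,u})=\dv E_{z,u},\qquad \vartheta_2(E_{z,u})=\tr(\ad_u\circ\, r_z)
\]
at the positive tips, and by $\vartheta_1=\vartheta_2=0$ at the positive simple poles.

We check that $\vartheta$ does not depend on the family $A$. Both summands are unchanged by gauge transformations which are independent of $\rho$. So let the value of the gauge transformation at $z$ be $h(\rho)$, with $h=1$ at the point considered, and put $\eta(c)=E_{z,c}h$. Then $E_{z,u}$ is replaced by $E_{z,\Ad(h)u}$, which changes its divergence by $-\tr(\ad_u\circ\,\eta)$. At the same time $r_z$ is replaced by $r_z+\eta$. The two changes cancel. Thus $\vartheta$ is globally defined and $\K^P$-invariant.

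It suffices to prove \eqref{eq:ricci} for $U=E_{z,u}$ and $Y=E_{s,a}$, with $z\in S_+$ and $s\in S_-$. If $z$ is a simple pole, then $U$ is $\nabla^+$-parallel by \eqref{eq:frame}, and all three terms vanish. Assume that $z$ is a tip. Write $E_c=E_{z,c}$ and $r=r_z$, and expand $\psi:=\phi_{s,a}=\psi_0+\psi_1\zeta+O(\zeta^2)$ at $z$.

The commutator of $\Dc^+_{E_c}$ and $\Dc^-_Y$ commutes with $\bar\partial_A$. Therefore
\[
\chi:=E_c\psi-Y\phi_{z,c}+[\phi_{z,c},\psi]
\]
solves \eqref{eq:dbar} for the vector $[E_c,Y]$. It is regular on $S\setminus\{z,s\}$ and simple at $z$ and $s$, with
\[
e_z(\chi)=[c,\psi_0],\qquad e_s(\chi)=[\phi_{z,c}(s),a].
\]
By Lemma \ref{lem:solve}(2) and \eqref{eq:frame}, it follows that $\chi=\phi_{z,[c,\psi_0]}+\phi^-_{\nabla^-_{E_c}Y}$. Comparing the constant terms at $z$ gives
\begin{equation}\label{eq:MC}
E_c\psi_0-\phi^-_{\nabla^-_{E_c}Y}(z)=[\psi_1,c]+\big(Yr+[\ad_{\psi_0},r]\big)(c).
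\end{equation}

Let $N(c)$ denote the left-hand side of \eqref{eq:MC}. Since $\nabla^+_YU=E_{[\psi_0,u]}$, the terms in \eqref{eq:ricdiv} are
\begin{align*}
\dv(\nabla_Y^+U)-Y(\dv U)&=\sum_c\la[E_c\psi_0,u],c\ra-(\nabla_Y^+\vartheta_1)(U),\\
\tr\big(X\mapsto\nabla^+_{\nabla^-_XY}U\big)&=\sum_c\big\la[\phi^-_{\nabla^-_{E_c}Y}(z),u],c\big\ra ,
\end{align*}
where $c$ runs over an orthonormal basis of $\kg$. Hence
\[
\Ric^+(Y,U)+(\nabla^+_Y\vartheta_1)(U)=-\tr(\ad_u\circ N).
\]
Now substitute the right-hand side of \eqref{eq:MC} for $N$. The first term contributes
\[
-\tr(\ad_u\ad_{\psi_1})=\la\psi_1,u\ra=\oint\la L_Y^-,\Phi_U\ra .
\]
The second contributes
\[
-Y\tr(\ad_u r)+\tr(\ad_{[\psi_0,u]}r)=-(\nabla^+_Y\vartheta_2)(U).
\]
This proves \eqref{eq:ricci}.
\end{proof}

\section{The generalized Ricci flow of a slit surface}\label{sec:flow}

Write $\nabla_w$ for the operator defined on holomorphic sections by $\dd_A\psi=(\nabla_w\psi)\,\omega$. It is skew-symmetric for $\oint$, because exact forms have no residues. From the definition of $L^\pm$ we have $[\nabla_w,\Dc_X^\pm]=\ad L_X^\pm$. Therefore
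\begin{equation}\label{eq:bianchi}
L^+-L^-=\nabla_w\Phi,\qquad \dd^-L^-=\nabla_wF^- .
\end{equation}
Define endomorphisms $B^\pm$ of $TM$, and a $3$-form $\Lambda$, by
\[
g(B^\pm X,Y)=\oint\la L_X^\pm,\Phi_Y\ra,\qquad \Lambda(X,Y,W)=\sum_{\rm cyc}\oint\la L^\pm_X,[\Phi_Y,\Phi_W]\ra .
\]
By the first identity in \eqref{eq:bianchi}, neither $\Lambda$ nor $g(B^\pm X,X)$ depends on the sign. We write $(B\cdot H)(X,Y,W)=\sum_{\rm cyc}H(BX,Y,W)$.

\begin{proof}[Proof of Theorem \ref{main_flow}]
The pair was constructed in Section \ref{sec:ricci}. By Theorem \ref{thm:ricci}, it remains to verify the hypotheses of Lemma \ref{lem:gauge} for $\beta=g(B^-\cdot,\cdot)$.

For $t$ in a short interval, the surfaces $\Sigma_t$ agree outside small neighbourhoods of the tips, where $A$ vanishes. So we may take $A$ independent of $t$. A dot denotes the derivative in $t$ at fixed $w$. Residues are integrals over fixed contours in the flat coordinate, so we may differentiate under $\oint$.

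Near a tip in $S_\pm$ we have $w=w_0\mp\frac t2\pm\frac12\zeta^2$. Hence the operator $\partial_t\mp\frac12\partial_w$ annihilates $\zeta$, and it preserves the property of being regular, or simple, at that tip.

Consider the holomorphic section $\dot\phi^-_X+\frac12L_X^-$. On $S_-$ it is simple. On $S_+$ it differs from $L^-_X$ by the regular section $\dot\phi_X^--\frac12L_X^-$. So it lies in $\Hc_\rho$, and by \eqref{eq:res} it equals $\Phi_{B^-X}$. In the same way, $\dot\phi_X^+-\frac12L_X^+=-\Phi_{B^+X}$. Therefore
\[
\dot\Phi_X=\tfrac12(L_X^++L_X^-)-\Phi_{(B^++B^-)X}.
\]
Differentiating \eqref{eq:gH}, we obtain
\[
\dot g(X,X)=-g\big((B^++B^-)X,X\big)=-2\beta(X,X),\qquad \dot H=-\Lambda-(B^++B^-)\cdot H .
\]

It remains to compute $\dd b$, where $b(X,Y)=\oint\la L_X^-,\Phi_Y\ra-\oint\la L_Y^-,\Phi_X\ra$. The Leibniz rule for $\dd^-$ gives
\[
\dd b(X,Y,W)=\sum_{\rm cyc}\oint\la(\dd^-L^-)_{XY},\Phi_W\ra-\sum_{\rm cyc}\oint\la L^-_X,(\dd^-\Phi)_{YW}\ra .
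\]
By \eqref{eq:res}, $\oint\la F^+,L^+\ra=\oint\la F^-,L^-\ra=0$. Using \eqref{eq:bianchi} and then \eqref{eq:structure}, the first sum equals
\[
-\sum_{\rm cyc}\oint\la F^-_{XY},L_W^+\ra=-\sum_{\rm cyc}\oint\la[\Phi_X,\Phi_Y]+\Phi_{\tau(X,Y)},L_W^+\ra=-(\Lambda+B^+\cdot H)(X,Y,W).
\]
By \eqref{eq:dPhi} and \eqref{eq:structure}, $(\dd^-\Phi)_{YW}=\Phi_{\tau(Y,W)}-2F^-_{YW}$. So the second sum equals $(B^-\cdot H)(X,Y,W)$. Thus $\dd b=\dot H$, and Lemma \ref{lem:gauge} applies.
\end{proof}

\begin{rmk}\label{rmk:disc}
If $\Sigma$ is a disc, then $M=\K^P/\Delta\K$ has no non-zero invariant $1$-form. So $\vartheta=0$, and no diffeomorphisms are needed.

For example, let $\Sigma$ be the plane slit along $(-\infty,0]$ and $[T,\infty)$. It is the upper half-plane with $\omega=2T\zeta(1-\zeta^2)^{-2}\dd\zeta$, and \eqref{eq:gH} gives $(g_\Sigma,H_\Sigma)=(\frac T2g_0,0)$. Theorem \ref{main_flow} recovers the shrinking solution $\frac{T-t}{2}g_0$ of the Ricci flow.
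\end{rmk}

\section{Long-time behaviour}\label{sec:long}

\subsection{Surfaces with long strips}
We first give a criterion for $(g_\Sigma,H_\Sigma)$ to be close to a Bismut-flat pair.

\begin{defn}\label{def:dec}
Let $k\in\R^n_{>0}$ and $L\geq1$. A \emph{$(k,L)$-decomposition} of $\Sigma$ is a collection of disjoint flat regions, containing no tips, of the following two kinds:
\begin{itemize}
\item rectangles $R_e=\{|x|\le L,\ 0\le y\le k_e\}$, $e=1,\dots,n$, with horizontal sides on $\partial\Sigma$;
\item for each double pole $p$, a region $Q_p=\{|x|\le L+|y|\}$ in the closed upper or lower half-plane, which has its base on $\partial\Sigma$ and tends to $p$.
\end{itemize}
Their midlines $\{x=0\}$, denoted by $c_e$ and $c_p$, must satisfy:
\begin{enumerate}
\item[(a)] the arcs $c_e$ cut $\Sigma$ into discs, each containing exactly one pole;
\item[(b)] the arcs $c_e$ and $c_p$ together form the frontier of a region $\Sigma_+$ with $\Sigma_+\cap S=S_+$, which lies to the left of each $c_e$.
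\end{enumerate}
\end{defn}

Over each disc in (a), a flat bundle is trivialized by its trivialization at the pole. The transition functions $\rho_e\in\K$ across the arcs $c_e$ identify $M$ with $\K^n$. Explicitly, we take $A=0$ outside the rectangles, and $A=h_e^{-1}\dd h_e$ on $R_e$. Here $h_e(x)$ is a path from $1$ to $\rho_e$ which is constant near $x=\pm L$.

\begin{prop}\label{prop:strips}
For each $k$ and each $m\in\mathbb N$ there are constants $C,L_0$ with the following property. If $\Sigma$ has a $(k,L)$-decomposition with $L\geq L_0$, then
\[
\|(g_\Sigma,H_\Sigma)-\Bc(k)\|_{C^m(\K^n)}\le C/L .
\]
\end{prop}

\begin{proof}
On $R_e$ we express sections in the trivialization of the disc lying to the left of $c_e$. In this trivialization, $XA=\dd\big((Xh_e)h_e^{-1}\big)$. Put $\theta_e=\dd\rho_e\,\rho_e^{-1}$.

For $\Psi\in\Hc_\rho$, the form $\im(\Psi\omega)$ is closed and vanishes along $\partial\Sigma$. So its flux
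\[
\xi_e(\Psi)=\int_0^{k_e}\re\Psi(x+iy)\,\dd y
\]
through $R_e$ does not depend on $x$.

\medskip
\noindent\textbf{Claim 1.} For $X\in T_\rho M$ and $\Psi\in\Hc_\rho$,
\begin{equation}\label{eq:recip}
\oint\la\Phi_X,\Psi\ra=-\frac1\pi\sum_e\la\theta_e(X),\xi_e(\Psi)\ra .
\end{equation}

The form $\alpha=\la\phi_X^+,\Psi\ra\omega$ is real on $\partial\Sigma$. Its only singularities are simple poles on $S_+$, and its residues there add up to the left-hand side. Moreover, $\dd\alpha=\la XA\wedge\Psi\omega\ra$. We apply Stokes' theorem on $\Sigma$ with small half-discs removed, and take imaginary parts. This gives
\[
-\pi\sum\Res\alpha=\im\int_\Sigma\la XA\wedge\Psi\omega\ra=\sum_e\la\theta_e(X),\xi_e(\Psi)\ra ,
\]
as claimed.

\medskip
In particular, $\xi\colon\Hc_\rho\to\kg^n$ is injective, hence an isomorphism. Fix $\xi\in\kg^n$ with $|\xi|\le1$, and let $\Psi^\xi\in\Hc_\rho$ be the section with flux $\xi$.

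\medskip
\noindent\textbf{Claim 2.} For $L$ large,
\[
\Psi^\xi=\xi_e/k_e+O(e^{-\pi L/\max k})\quad\text{on }c_e,\qquad \Psi^\xi=O\big((L+|y|)^{-1}\big)\quad\text{on }c_p .
\]
The same bounds hold for the derivatives in $\rho$ up to order $m$, with constants depending only on $k$, $m$ and $\K$.

\medskip
On each disc $D$ in (a), write $\im(\Psi^\xi\omega)=\dd v_D$. The function $v_D$ is harmonic, continuous at the tips, and constant on each arc of $\partial\Sigma\setminus P$. It is bounded near the pole, since $\Psi^\xi\omega$ has at most a simple pole there, with real residue. We normalize $v_D$ to vanish on one boundary arc. Its values on the other arcs are then sums of at most $2n$ terms, each of norm at most one.

On the left half of $R_e$ we have
\[
v_D=\text{const}+\xi_ey/k_e+u_e,
\]
where $u_e$ is harmonic on all of $R_e$ and vanishes on its horizontal sides. On the right half, the same expression describes $\Ad(\rho_e)v_{D'}$, with another constant. Here $D'$ is the disc to the right of $c_e$.

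Let $\mu=\max_e\sup_{c_e}|u_e|$. The maximum principle on the discs gives $|v_D|\le C+\mu$. Hence $|u_e|\le C+\mu$ on $R_e$. Expanding $u_e$ in a sine series, we get
\[
\mu\le Ce^{-\pi L/\max k}(C+\mu).
\]
For large $L$, it follows that all $v_D$ are uniformly bounded, and that $u_e$ and its gradient are $O(e^{-\pi L/\max k})$ on $c_e$. Since $\Psi^\xi=\partial_yv_D+i\partial_xv_D$, this is the first estimate.

After reflection in the base of $Q_p$, the function $v_D$ is harmonic and bounded on the disc of radius $(L+|y|)/2$ about $iy$. The gradient estimate gives the second bound.

The derivatives of $v_D$ and $u_e$ in $\rho$ are again harmonic. They satisfy the same relations, up to terms of lower order which come from differentiating $\Ad(\rho_e)$. The same argument therefore applies to them by induction on the order. This proves the claim.

\medskip
By (b) and Stokes' theorem on $\Sigma_+$, for holomorphic sections $\psi,\psi'$ we have
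\[
\oint\la\psi,\psi'\ra=\frac1\pi\sum_e\int_{c_e}\re\la\psi,\psi'\ra\,\dd y+\frac1\pi\sum_p\pm\int_{c_p}\re\la\psi,\psi'\ra\,\dd y .
\]
Thus Claim 2 gives, with errors measured in $C^m$,
\[
\oint\la\Psi^\xi,\Psi^{\xi'}\ra=\sum_e\frac{\la\xi_e,\xi_e'\ra}{\pi k_e}+O(L^{-1}),\qquad
\oint\la[\Psi^\xi,\Psi^{\xi'}],\Psi^{\xi''}\ra=\sum_e\frac{\la[\xi_e,\xi_e'],\xi_e''\ra}{\pi k_e^2}+O(L^{-1}).
\]
Comparing the first formula with \eqref{eq:recip}, we find $\xi_e(\Phi_X)=-k_e\theta_e(X)+O(L^{-1})$. Substituting this into \eqref{eq:gH} concludes the proof.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{main_long} when $T=\infty$]
The solution is immortal by Theorem \ref{main_flow}. If $\omega$ has no zeros, then $\Sigma$ is an infinite strip, which has a $(k,L)$-decomposition for every $L$. So assume that $\omega$ has a zero.

We use the structure of the horizontal trajectories of $\omega$ on $C$; see \cite[\S11]{Str84} and \cite[\S3.4]{BS15}. The trajectories joining a zero to a zero or to a pole cut $C$ into half-planes, infinite horizontal strips, ring domains and spiral domains. Domains of the last two kinds are bounded by trajectories joining zeros, and they contain no trajectory which tends to a pole.

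Since $T=\infty$, all trajectories joining zeros lie in $\partial\Sigma$. A ring or spiral domain would therefore contain the interior of $\Sigma$ or its mirror image. This is impossible, because there are interior trajectories tending to each pole. Hence every separatrix tends to a pole, and the separatrices cut $\Sigma$ into half-planes and strips. Let $k_e$ be the widths of the strips.

Each side of one of these pieces consists of arcs of $\partial\Sigma$ and at most two separatrices, one pointing left and one pointing right. Fix a flat coordinate on each piece. Then $\Sigma_t$ is obtained from the pieces by gluing in pairs some boundary rays contained in $\{x\le C-t/2\}$, and some boundary rays contained in $\{x\geq t/2-C\}$. The former start at positive tips, and the latter at negative tips.

These gluings arrange the left halves of the pieces in chains, and likewise the right halves. No chain closes up, since all poles lie on $\partial\Sigma$. No chain contains two half-planes, since all poles have order at most two. A chain of left half-strips is a positive simple pole, and a chain of right half-strips is a negative one. A half-plane together with its two chains is a double pole.

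It follows that the midlines of the strips cut $\Sigma_t$ into discs with one pole each. In particular there are $|P|-\chi(\Sigma)=n$ strips. Condition (b) holds with $\Sigma_+$ equal to the union of the left halves. So for large $t$, the surface $\Sigma_t$ has a $(k,t/3)$-decomposition, with coordinates $\rho_e$ independent of $t$. By Proposition \ref{prop:strips}, $(g_{\Sigma_t},H_{\Sigma_t})=\Bc(k)+O(1/t)$ in every $C^m$ norm.
\end{proof}

\subsection{Finite-time singularities}

\begin{proof}[Proof of Theorem \ref{main_long} when $T<\infty$]
It suffices to prove the lower bound in (1), which is invariant under diffeomorphisms and rules out a smooth extension.

We work at the trivial flat bundle. There $\Hc_\rho=\Hc^0\otimes\kg$, where $\Hc^0$ is the corresponding space of scalar functions. Let $u\in\Hc^0$ satisfy $\oint u^2=1$, and let $\Phi_X=ua$ and $\Phi_Y=ua'$, with $[a,a']\neq0$. By \eqref{eq:structure}, \eqref{eq:curv} and \eqref{eq:res},
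\[
|[a,a']|^2\oint u^4=2R^+(X,Y,X,Y)+|\tau(X,Y)|^2 .
\]
By \eqref{eq:gH}, we also have $|\oint u^3|\le C|H|$. Put $\varepsilon=(T-t)/2$, and suppose that (1) fails. Then there is a sequence $\varepsilon\to0$ along which
\begin{equation}\label{eq:contra}
\varepsilon^{1/2}\oint u^3\to0,\qquad \varepsilon\oint u^4\to0
\end{equation}
for every choice of such $u$ on $\Sigma_t$. Below we pass to subsequences freely.

Call the shortest saddle connections of $\Sigma_t$ \emph{necks}. They have length $2\varepsilon$. At time $T$ they are cut completely, which leaves a possibly disconnected surface $\Sigma_T$. Since $\Sigma$ is connected, some neck has a side on a component of $\Sigma_T$ which contains a pole. Let $z$ be the positive tip of this neck. Let $u\in\Hc^0$ be regular on $S_+\setminus\{z\}$, with $|e_z(u)|=1$. By \eqref{eq:res}, $|e_s(u)|\le1$ for all $s\in S$.

Fix a small $\delta>0$, and centre the flat coordinate at the midpoint of any neck. The double of the slit disc $\{|w|\le\delta\}$ is the curve $\sigma^2=w^2-\varepsilon^2$. On this curve,
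\[
u=p(w)+q(w)/\sigma,\qquad |q(\pm\varepsilon)|\le\varepsilon^{1/2},
\]
where $p$ and $q$ are holomorphic for $|w|\le\delta$. As $\varepsilon\to0$, $\sigma$ tends to $w$ on one side of the neck and to $-w$ on the other.

Let $m$ be the supremum of $|u|$ outside the $\delta$-discs about the midpoints of the necks and about the final positions of the other tips. Put $\bar m=\max(m,\varepsilon^{-1/2})$. By the maximum principle, $p/\bar m$ and $q/\bar m$ are bounded. So is the regular part of $u/\bar m$ at the other tips, while its polar part there tends to zero. The limit of $q/\bar m$ vanishes at $w=0$.

Hence $u/\bar m$ converges to a function which is holomorphic on the double of each component of $\Sigma_T$. This limit is locally constant, and it vanishes on the components containing a pole. Up to sign, its jump across a neck is
\[
2\lim\frac{q'(0)}{\bar m}=\lim\frac{q(\varepsilon)-q(-\varepsilon)}{\varepsilon\bar m}.
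\]
If $\varepsilon^{1/2}m\to\infty$, then all these jumps vanish, and the limit is zero. This contradicts $\bar m=m$. So $\varepsilon^{1/2}m$ is bounded.

We return to the chosen neck. Choose the sign of $\sigma$ so that $\sigma\to w$ on the side containing a pole, and the sign of $u$ so that $q(\varepsilon)=\varepsilon^{1/2}$. By the above, $\varepsilon^{1/2}q\to\gamma w$ and $\varepsilon^{1/2}p\to-\gamma$ for some constant $\gamma$. In the rescaled coordinate $w/\varepsilon=1+\frac12\zeta^2$ we obtain
\[
\varepsilon^{1/2}u\ \longrightarrow\ -\gamma+\frac{1+\frac\gamma2\zeta^2}{\zeta\sqrt{1+\zeta^2/4}}=\frac1\zeta-\gamma+\Big(\frac\gamma2-\frac18\Big)\zeta+O(\zeta^2).
\]
Among the points of $S_+$, only $z$ contributes to $\oint u^3$ and $\oint u^4$. Therefore
\[
\varepsilon^{1/2}\oint u^3\to-3\gamma,\qquad \varepsilon\oint u^4\to6\gamma^2+2\gamma-\tfrac12 .
\]
These two limits cannot both vanish, which contradicts \eqref{eq:contra}.
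\end{proof}

\section{Flows between Bismut-flat metrics}\label{sec:IET}

\begin{proof}[Proof of Theorem \ref{main_IET}]
Let $\ell=k_1+\dots+k_n$ and $L>\ell$. Start from the half-plane $\{y\geq0\}$, and slit it along the following rays:
\begin{itemize}
\item $(-\infty,-2L]+iy$, where $y$ is the upper endpoint of one of $f(I_1),\dots,f(I_n)$;
\item $[2L,\infty)+iy$, where $y$ is the upper endpoint of one of $I_1,\dots,I_{n-1}$.
\end{itemize}
This creates half-strips at the heights $f(I_e)$ on the left, and at the heights $I_e$, $e<n$, on the right. For $e<n$, truncate the right half-strip $I_e$ at $x=4L$ and the left half-strip $f(I_e)$ at $x=-4L$. Glue the two new edges by a translation. The half-strip $f(I_n)$ is left infinite.

The result is a slit surface $\Sigma^L$ with one positive simple pole and one double pole. Its tips are negative at $x=-2L$ and positive at $x=2L$.

For $e<n$, take $R_e$ centred at the glued edge. Take $R_n$ far out in the infinite half-strip, and take $Q=\{|x|\le L+y\}$. These regions form a $(k,L)$-decomposition, in which $\Sigma_+$ consists of $\{x\geq0\}$ and the part of the infinite half-strip to the left of $c_n$. By Proposition \ref{prop:strips},
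\[
(g_{\Sigma^L},H_{\Sigma^L})\longrightarrow\Bc(k)\qquad\text{in }C^\infty\text{ as }L\to\infty .
\]

We now follow the horizontal trajectories from left to right. A trajectory crossing $\{x=0\}$ at a height $y$ in the interior of $I_e$, $e<n$, crosses it next at the height $f(y)$. If $y>\ell-k_n$, the trajectory escapes to the double pole.

The negative tips lie at the height $\ell$ and at the interior endpoints of $\{f(I_e)\}$. The positive tips lie at the interior endpoints of $\{I_e\}$. A saddle connection would therefore give a connection of $f$. So $T(\Sigma^L)=\infty$.

The region $\{y>\ell\}$ is a half-plane bounded on the left by $\partial\Sigma^L$. Hence all $n$ strips of Theorem \ref{main_long} come from the simple pole. The trajectories coming from this pole first cross $\{x=0\}$ at the heights $f(y)$, $y\in I_n$. Each one then follows the orbit of $y$ until it returns to $I_n$. So the strips correspond to the subintervals of $I_n$ with constant itinerary, and their widths are $k_1',\dots,k_n'$. By Theorem \ref{main_long}, the flow is immortal and converges to $\Bc(k')$ up to diffeomorphisms.

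It remains to check the torsion class. In the coordinates $\rho_e$, the limit of $(g_{\Sigma^L_t},H_{\Sigma^L_t})$ is the pull-back of $\Bc(k')$ by the map whose components are the return words $\rho_n\rho_{e_1}\cdots\rho_{e_j}$. This map does not depend on $L$. Since $\dot H$ is exact, the class $[H_{\Sigma^L}]$ does not depend on $L$ either. Letting $L\to\infty$ shows that it is the class of $\Bc(k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_het}]
For $t\in\R$, let $\Sigma_t$ be the half-plane $\{y\geq0\}$ slit along
\[
(-\infty,t/2]+ik_1\qquad\text{and}\qquad[-t/2,\infty)+ik_2 .
\]
This is a disc with three poles: a strip end $p_1$ on the left, a half-plane end $p_2$, and a strip end $p_3$ on the right. By Theorem \ref{main_flow} and Remark \ref{rmk:disc}, the pairs $(g_{\Sigma_t},H_{\Sigma_t})$ form an eternal $\K^3$-homogeneous solution of \eqref{eq:GRF}.

Let $\rho_{ij}$ be the transition function from $p_i$ to $p_j$. For $t\ll0$, two rectangles in the strip ends and a region $Q$ between the tips form a $((k_1,k_2),|t|/3)$-decomposition. So the backward limit is $\Bc(k_1,k_2)$ in the coordinates $(\rho_{12},\rho_{23})$.

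The horizontal strips are $\{0<y<k_1\}$ and $\{k_1<y<k_2\}$. So the forward limit is $\Bc(k_1,k_2-k_1)$ in the coordinates $(\rho_{13},\rho_{23})$.

Now take $(k_1,k_2)=(\pi,2\pi)$, and identify $M$ with $\mathsf G=\K\times\K$ through $(\rho_{23},\rho_{13})$. Then $\K^3$ acts as $\mathsf G\times\Delta\K$, and the forward limit is the Killing pair. Since $\rho_{12}=\rho_{13}\rho_{23}^{-1}$, the backward limit metric is $2|a_1|^2+|a_1-a_2|^2$ on $\kg\oplus\kg$. This is the metric $g_{1,3,1}$ of \cite[\S7]{FLS26}. The two $3$-forms agree as well, since both are harmonic for this metric and lie in the Cartan class.
\end{proof}

\end{document}
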